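\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\one{\mathbf{1}}
\def\ev{\mathbf{1}_{\mathrm{ev}}}
\def\od{\mathbf{1}_{\mathrm{od}}}
\def\h{\tfrac12}
\newcommand{\saw}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Minimal triangulations of lens spaces]{Equivariant systems of parameters, signatures and minimal triangulations of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
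The complexity of a closed $3$-manifold is the least number of tetrahedra needed to triangulate it. A conjecture of Matveev and of Jaco and Rubinstein expresses the complexity of the lens space $L(p,q)$ in terms of the continued fraction of $p/q$. We prove the conjecture for $L(p,1)$ when $p$ is odd, which completes the case $q=1$, and for a large class of lens spaces of prime order. We also show that it is asymptotically correct for almost all lens spaces. The bounds come from the face ring of the universal cover, reduced modulo an equivariant linear system of parameters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Symmetry can force a triangulation to be large. The $3$-sphere is the boundary of a simplex, and every free linear action of a finite group on it preserves some triangulation. It is much harder to say how many orbits of tetrahedra such a triangulation must have, even when the group is cyclic. In this paper we bound this number from below using commutative algebra. The bounds are exact in infinitely many cases and asymptotically exact in almost all cases.

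We begin with some background. A \emph{triangulation} of a closed $3$-manifold $M$ is a finite set of tetrahedra, with faces glued in pairs by affine maps, such that the quotient is $M$. It need not be a simplicial complex. The \emph{complexity} $c(M)$ is the least number of tetrahedra in a triangulation, and a triangulation attaining it is \emph{minimal}. Throughout, $p \ge 4$ and $1 \le q < p$ are coprime integers, and $p/q = [a_1,\ldots,a_\ell]$ is the regular continued fraction with $a_\ell \ge 2$. Set
\[
S = S(p,q) := a_1 + \cdots + a_\ell, \qquad o = o(p,q) := |\{ j : 1 < j < \ell,\ a_j \textrm{ is odd} \}|.
\]
The lens space $L(p,q)$ has a layered triangulation with $S-3$ tetrahedra \cite{Mat90,JR06}. The following conjecture is due to Matveev \cite{Mat90} and, independently, to Jaco and Rubinstein \cite{JR06}.

\begin{conjecture}\label{c:main}
For all $p \ge 4$, we have $c(L(p,q)) = S(p,q) - 3$.
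\end{conjecture}

The conjecture has been checked by computer for lens spaces of small complexity, and in particular whenever $c(L(p,q)) \le 9$ \cite{MP01}. Jaco, Rubinstein and Tillmann proved it for $L(2n,1)$ and some related families \cite{JRT09,JRT11}; see also \cite{Nak17}. Their arguments start from a nonzero class in $H^1(M;\Z/2\Z)$, and so require $p$ to be even. As far as we know, the conjecture has not been established for any infinite family with $p$ odd. For general $p$, Matveev and Pervova \cite{MPe01} proved that
\begin{equation}\label{e:MP}
c(L(p,q)) \ge 2\log_5 p - 1.
\end{equation}
Cha \cite{Cha16} used $\rho$-invariants to show that $c(L(p,1)) \ge (p-3)/627419520$, and Lackenby and Purcell \cite{LP24} showed that $c(L(p,q))/S(p,q)$ is bounded below by a positive constant.

Our first result settles the case $q = 1$. The even case is the theorem of \cite{JRT09}, and we prove the odd case.

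\begin{theorem}\label{t:Lp1}
For all $p \ge 4$, we have $c(L(p,1)) = p-3$.
\end{theorem}

When $p$ is prime, we also obtain exact values for continued fractions of greater length.

\begin{theorem}\label{t:prime}
Let $p$ be a prime and let $p/q = [a_1,\ldots,a_\ell]$. Assume that $a_j \ge 4$ for all $j$. Then
\[
c(L(p,q)) \ge S - 2 - \max(o,1).
\]
In particular, Conjecture~\ref{c:main} holds for $L(p,q)$ if at most one of $a_2,\ldots,a_{\ell-1}$ is odd, for example if $\ell \le 3$.
\end{theorem}

For an arbitrary lens space, the gap between our lower bound and the conjecture is governed by the number of partial quotients.

\begin{theorem}\label{t:general}
Let $p/q = [a_1,\ldots,a_\ell]$.
\begin{enumerate}
\item\label{i:odd} If $p$ is odd, then $c(L(p,q)) \ge S - 3o - 10$.
\item\label{i:all} For any $p$ and any integer $n \ge 1$, we have $(1 + \frac{1}{4n})\,c(L(p,q)) \ge S - 3o - 14 - 12 \cdot 2^n$.
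\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:asymptotic}
Every lens space satisfies $S(p,q) \le 7c(L(p,q)) + 38$. Moreover, fix $\varepsilon > 0$. As $p \to \infty$, the proportion of residues $q$ coprime to $p$ for which
\[
c(L(p,q)) \ge (1-\varepsilon)S(p,q) \quad \textrm{and} \quad \left| \frac{c(L(p,q))}{\log p \log\log p} - \frac{12}{\pi^2} \right| < \varepsilon
\]
tends to $1$.
\end{corollary}

We do not prove Conjecture~\ref{c:main} in full. For instance, when $p$ and $q$ are consecutive Fibonacci numbers, our bounds do not improve on \eqref{e:MP}.

The proofs are based on an idea of Stapledon \cite[Theorem~1.4]{Stp23}. He shows that an invariant lattice triangulation of a lattice polytope gives a Cohen--Macaulay ring together with a linear system of parameters (l.s.o.p.) that spans a prescribed representation. The character of the quotient is independent of the triangulation and must be effective, and this obstructs the existence of invariant triangulations. Characters of such quotients were used earlier to bound face numbers by Stanley \cite{Sta87} and Adin \cite{Adi95}. We apply this mechanism to the universal cover of a triangulated lens space, with three changes.

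Firstly, we apply effectiveness separately to the positive and negative parts of the Poincar\'e pairing on the quotient. Their difference does not depend on the triangulation, up to multiples of the regular representation (Theorem~\ref{t:signature}). It is expressed by Dedekind--Rademacher sums, which up to normalization are the Casson--Gordon invariants of the lens space \cite{CG86}. Secondly, the representation spanned by the l.s.o.p.\ is ours to choose, and the best choice is far from the one that defines the lens space. Thirdly, a minimal triangulation may have no equivariant l.s.o.p., for example because an edge is null-homotopic. We then subdivide, and find an isotropic subspace that pays for the subdivision (Proposition~\ref{p:inequality}).

Several ingredients have precedents. The use of signature invariants to bound complexity is due to Cha \cite{Cha16}. Korepanov and Martyushev \cite{KM02} placed the universal cover of a lens space equivariantly in Euclidean space and studied the determinant of a closely related form on edges. Following a signature through bistellar moves goes back to McMullen \cite{McM93}, and our treatment of edges of degree three is modelled on \cite{JRT09}.

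The paper is organized as follows. In Section~\ref{s:signature}, we compute the equivariant signature. In Section~\ref{s:minimal}, we apply it to minimal triangulations and prove Theorem~\ref{t:Lp1}. In Section~\ref{s:fractions}, we estimate Dedekind--Rademacher sums and prove the remaining results.

\emph{Notation and Conventions}: We write $G = \Z/p\Z$ additively and set $\zeta = e^{2\pi i/p}$. If $U$ is a real representation of $G$ and $k \in G$, then $U^k$ is the subspace of $U \otimes_\R \C$ on which each $g$ acts by $\zeta^{kg}$. When $p$ is odd, $k/2$ is computed in $G$. We set $\delta_k = 1$ if $k = 0$ in $G$, and $\delta_k = 0$ otherwise. For $x \in \R$, let $\saw{x} = x - \lfloor x \rfloor - \frac12$ if $x \notin \Z$, and $\saw{x} = 0$ if $x \in \Z$.

\section{Face rings and equivariant signatures}\label{s:signature}

In this section, we attach a signature function to a triangulated lens space. Section~\ref{ss:facerings} contains background, the function is defined in Section~\ref{ss:frames}, and it is computed in Section~\ref{ss:formula}.

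\subsection{Face rings of triangulated spheres}\label{ss:facerings}

Details on the material below can be found in \cite{Sta91} and \cite[Chapter~3]{BP15}. Let $\Delta$ be a triangulation of an oriented $(d-1)$-sphere, and let $V$ be a real vector space of dimension $d$ with a volume form $\det$. We only need $d = 2$ and $d = 4$.

\begin{definition}
A \emph{frame} on $\Delta$ assigns a vector $z_v \in V$ to each vertex $v$, so that the $d$ corners of every facet are sent to a basis of $V$.
\end{definition}

Fix a frame. No facet has two of its corners identified, so the faces of $\Delta$ form a simplicial poset. The \emph{face ring} $\R[\Delta]$ consists of the tuples $f = (f_\tau)$, indexed by facets, where $f_\tau \in \R[x_v : v \in \tau]$ and the restrictions to common faces agree. The elements $x_v$ form a basis in degree $1$. In degree $2$, a basis consists of the $x_v^2$ and one element $x_e$ for each edge $e$. If $e$ joins $v$ and $w$, then $x_e$ equals $x_vx_w$ on the facets containing $e$, and is zero on the others.

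We embed $V^*$ in $\R[\Delta]_1$ by $\theta \mapsto \sum_v \theta(z_v)x_v$. For each facet $\tau$, this identifies $\R[x_v : v \in \tau]$ with $\Sym V^*$, so a basis of $V^*$ is an l.s.o.p. Let $A = A(\Delta) := \R[\Delta]/(V^*)$.

\begin{theorem}\cite{Sta91}\label{t:gorenstein}
The ring $\R[\Delta]$ is Gorenstein, and in particular Cohen--Macaulay. The space $A_d$ is one-dimensional, and the multiplication pairings $A_i \times A_{d-i} \to A_d$ are perfect.
\end{theorem}

Let $\det \tau$ be the determinant of the vectors at the corners of $\tau$, listed in an order compatible with the orientation. Following Brion \cite{Bri97}, set
\begin{equation}\label{e:integral}
\int_\Delta f := \sum_\tau \frac{f_\tau}{\det\tau \prod_{v \in \tau} x_v}.
\end{equation}
This is a rational function on $V$. The poles contributed by the two sides of a codimension one face cancel, so it is a polynomial. Hence $\int_\Delta$ vanishes in degrees less than $d$, and, being $\Sym V^*$-linear, it induces a map $A_d \to \R$. This map is nonzero on the element $\prod_{v \in \tau} x_v$ supported on a single facet $\tau$, and so it is an isomorphism.

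\subsection{Equivariant frames}\label{ss:frames}

Write $S^3$ as the join $P_1 * P_2$ of two $p$-gons. Let $G$ act so that $1$ rotates $P_1$ by one step and $q$ rotates $P_2$ by one step. The quotient is $M = L(p,q)$.

For $\alpha \in G$, let $V_\alpha$ be the real plane $\C$, with $g$ acting by $\zeta^{\alpha g}$. Fix $\alpha,\beta \in G$ with $2\alpha \ne 0$ and $2\beta \ne 0$, and set
\[
V := V_\alpha \oplus V_\beta, \qquad s := \alpha+\beta, \qquad t := \alpha - \beta.
\]
The weights of $\bigwedge^2 V$ are $0,0,\pm s,\pm t$. Let $\lambda(k)$ be the number of times that $k$ occurs in this list.

A \emph{framed triangulation} of $M$ is a triangulation $\T$ together with a $G$-equivariant frame on its universal cover $\Delta$. In this case $G$ acts on $A$ and preserves $\int_\Delta$.

\begin{lemma}\label{l:dimension}
Let $\T$ be a framed triangulation of $M$ with $f_0$ vertices and $f_1$ edges. Then $\dim A_2^k = f_1 - 3f_0 + \lambda(k)$ for all $k \in G$.
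\end{lemma}
\begin{proof}
The ring $\R[\Delta]$ is Cohen--Macaulay and its l.s.o.p.\ spans the representation $V^*$. By \cite[Lemma~4.8]{Stp23}, or by the Koszul complex,
\[
[A_2] = [\R[\Delta]_2] - [V^*][\R[\Delta]_1] + [\textstyle\bigwedge^2 V^*]
\]
in the representation ring. Since $G$ acts freely, the first two terms are $f_0+f_1$ and $4f_0$ copies of the regular representation.
\end{proof}

The form $(f,f') \mapsto \int_\Delta ff'$ on $A_2$ extends to a nondegenerate Hermitian form on $A_2 \otimes_\R \C$, for which the subspaces $A_2^k$ are mutually orthogonal.

\begin{definition}
The \emph{signature function} of a framed triangulation sends $k \in G$ to the signature $\sigma(k)$ of this form on $A_2^k$.
\end{definition}

\subsection{The signature formula}\label{ss:formula}

Consider the Dedekind--Rademacher sum
\[
\rho(k) := 4\sum_{y \in G} \saw{qy/p}\saw{(k-y)/p}.
\]
It is an even function on $G$. Since $\saw{(n+1)/p} - \saw{n/p} = \frac1p - \h\delta_n - \h\delta_{n+1}$, we have
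\begin{equation}\label{e:difference}
\rho(k+1) - \rho(k) = -2\saw{qk/p} - 2\saw{q(k+1)/p}.
\end{equation}
For any $s,t \in G$, define
\[
F_{s,t}(k) := \rho(k+s) + \rho(k-s) - \rho(k+t) - \rho(k-t).
\]

\begin{theorem}\label{t:signature}
Let $\T$ be a framed triangulation of $L(p,q)$. Then $\sigma(k) - F_{s,t}(k)$ is independent of $k$.
\end{theorem}

Call two framed triangulations \emph{equivalent} if their signature functions differ by a constant.

\begin{lemma}\label{l:bistellar}
Two framed triangulations are equivalent if they differ by a bistellar move and their frames agree on common vertices.
\end{lemma}
\begin{proof}
We may assume that $\T'$ is obtained from $\T$ by a $1$--$4$ or a $2$--$3$ move. The move lifts to $p$ moves, across $4$-simplices $B_g$ that $G$ permutes simply transitively. Each facet of $B_g$ is a tetrahedron of $\Delta$ or $\Delta'$, so $\partial B_g$ is framed. The space $A_2(\partial B_g)$ is a line.

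Every vertex and edge of $\Delta$ or $B_g$ belongs to $\Delta'$. Discarding the other basis elements gives an equivariant map
\[
\R[\Delta']_2 \longrightarrow A_2(\Delta) \oplus \bigoplus_{g \in G} A_2(\partial B_g).
\]
By \eqref{e:integral}, with suitable orientations, the orthogonal sum of the forms on the right pulls back to the form $\int_{\Delta'} ff'$. The rank of the latter is $\dim A_2(\Delta')$. Both moves increase $f_1 - 3f_0$ by one, so by Lemma~\ref{l:dimension} this rank equals the dimension of the target. The map therefore induces an isometry from $A_2(\Delta')$ onto the target. The last summand is the regular representation with a definite form, so it adds the same number $\pm1$ to every $\sigma(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:signature}]
We first show that all framed triangulations are equivalent. The form on $\R[\Delta]_2^k$ varies continuously with the frame and has constant rank. Hence a small perturbation of the frame does not change $\sigma$.

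Let $\kappa$ be a cell of $\T$ that occurs at most once as a face of each tetrahedron and has a shellable link. The stellar subdivision at $\kappa$, with new vertex $y$, is a composite of bistellar moves: attach the $4$-simplices $y * \tau$ one at a time, as $\tau$ runs through the tetrahedra containing $\kappa$ in shelling order. Every tetrahedron created is a cone from $y$ over a triangle of $\T$. For generic $z_y$, all the intermediate triangulations are therefore framed, and Lemma~\ref{l:bistellar} applies.

The barycentric subdivision is obtained by such steps, at the tetrahedra, then the triangles, and then the edges. Subdividing twice, we may assume that $\T$ is a simplicial complex. The corners of a tetrahedron of $\Delta$ then lie in four different orbits, so a generic equivariant choice of vectors is a frame. Any two frames on $\T$ are equivalent: after perturbing them, we pass from one to the other by stellar subdivisions at the vertices, each of which changes the vectors on one orbit. Finally, any two simplicial triangulations of $M$ are related, up to isotopy, by bistellar moves through simplicial triangulations \cite{Moi52,Pac91}.

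It remains to treat one example, and we take $\Delta = P_1 * P_2$. Send the $j$th vertex of $P_1$ to $\zeta^{\alpha j} \in V_\alpha$, and the $j$th vertex of $P_2$ to $\zeta^{q\beta j} \in V_\beta$. This is an equivariant frame, since $2\alpha$ and $2\beta$ are nonzero. Put $\vartheta = 2\pi\alpha/p$. On $P_1$ we have $z_{j-1} + z_{j+1} = 2\cos\vartheta \, z_j$, and hence
\[
\int_{P_1} x_jx_{j+1} = \frac{1}{\sin\vartheta}, \qquad \int_{P_1} x_j^2 = -\frac{2\cos\vartheta}{\sin\vartheta}.
\]
The signature $\sigma_1(k)$ of $A_1(P_1)^k$ is therefore the sign of $(\cos(2\pi k/p) - \cos\vartheta)/\sin\vartheta$. The signature $\sigma_2(k)$ for $P_2$ is given by the same rule, with $qk$ and $q\beta$ in place of $k$ and $\alpha$. Up to additive constants,
\begin{align*}
\sigma_1(k) &= 2\saw{(k-\alpha)/p} - 2\saw{(k+\alpha)/p}, \\
\sigma_2(k) &= 2\saw{q(k-\beta)/p} - 2\saw{q(k+\beta)/p}.
\end{align*}
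Now $A(\Delta) = A(P_1) \otimes A(P_2)$, and $\int$ is multiplicative when $S^3$ is oriented as a join. So $A_2(\Delta)$ is the orthogonal sum of $A_1(P_1) \otimes A_1(P_2)$ and a hyperbolic plane with trivial action. Thus $\sigma(k) = \sum_y \sigma_1(k-y)\sigma_2(y)$, which equals $F_{s,t}(k)$ up to a constant.
\end{proof}

\begin{example}\label{e:17}
Let $(p,q) = (17,4)$. By \eqref{e:difference}, the values of $17(\rho(k) - \rho(0))$ for $k = 1,\ldots,8$ are $9,19,13,-9,-13,1,-1,-19$. For $(s,t) = (2,8)$, we find $F_{s,t}(0) - F_{s,t}(6) = 8$, $\lambda(0) = 2$ and $\lambda(6) = 0$. A framed one-vertex triangulation with $N$ tetrahedra has $N+1$ edges, so $|\sigma(k)| \le N - 2 + \lambda(k)$. Hence $8 \le 2N-2$. This gives $N \ge 5$, the value predicted by $17/4 = [4,4]$.
\end{example}

\section{Minimal triangulations}\label{s:minimal}

In this section, we extend the argument of Example~\ref{e:17} to minimal triangulations, which need not be framed. All our results hold when $c(M) \le 9$, since Conjecture~\ref{c:main} is known there \cite{MP01}. For the rest of the paper, $\T$ is a minimal triangulation of $M = L(p,q)$ with $N \ge 10$ tetrahedra. In particular, $p \ge S \ge 13$.

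\subsection{Edges of minimal triangulations}

The \emph{degree} $\deg e$ of an edge is the number of edges of tetrahedra that are identified to form it. We call these its \emph{copies}.

\begin{theorem}\cite{JR03,Bur04}\label{t:JR}
A minimal triangulation of a closed orientable irreducible $3$-manifold with at least three tetrahedra has one vertex, and has no edge of degree one or two.
\end{theorem}

So $\T$ has $N+1$ edges. Each oriented edge $e$ is a loop, with a \emph{class} $[e] \in \pi_1(M) = G$. The next lemma is a form of a known description of edges of degree three (cf.\ \cite{JR03,JRT09}).

\begin{lemma}\label{l:three}
There are at most $N/2$ edges of degree three. Each such edge $e$ can be assigned a \emph{partner} edge $e'$ with $[e] = \pm2[e']$, in such a way that an edge that is the partner of $j$ edges has degree at least $5j$.
\end{lemma}
\begin{proof}
If the copies of $e$ lay in three distinct tetrahedra, then a $3$--$2$ move would reduce $N$. So two copies lie in one tetrahedron $\tau$. They are consecutive around $e$, and hence two faces of $\tau$ are glued together, forming a triangle that contains $e$. There are three gluings of two faces that are compatible with an orientation. One of them creates an edge of degree one. For each of the other two, we can label the corners of $\tau$ so that the gluing is $012 \to 123$.

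Let $e'$ be the edge $01 = 12 = 23$. As $N > 1$, the faces $013$ and $023$ are glued to other tetrahedra, so $\deg e' \ge 4$. Hence $e$ is the edge $02 = 13$, and $[e] = \pm 2[e']$. The third copy of $e$ lies in a tetrahedron $\tau' \ne \tau$, and the two faces of $\tau'$ that meet along it are glued to $013$ and $023$. Each of these faces contains a copy of $e'$, so $\tau$ and $\tau'$ contain at least five copies in all.

The tetrahedron $\tau$ determines $e$, and $\tau'$ is its only neighbour. If the pairs $\{\tau,\tau'\}$ of two different edges met, then their union would be all of $\T$, and $N \le 3$. So the pairs are disjoint, and both claims follow.
\end{proof}

\begin{lemma}\label{l:classes}
Assume that $p$ is odd, and that the nonzero classes of edges form $n$ pairs $\pm g_1,\ldots,\pm g_n$. Then $p \le 3^n$.
\end{lemma}
\begin{proof}
Send an edge of class $\pm g_i$ to $\pm$ the $i$th basis vector of $\Z^n$, and an edge of class $0$ to $0$. Let $R$ be the subgroup generated by the images of the boundaries of the triangles. We obtain surjections $H_1(M) \to \Z^n/R \to G$, so $R$ has index $p$. Its generators have Euclidean length at most $3$, and $n$ of them are linearly independent. Now apply Hadamard's inequality.
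\end{proof}

\subsection{Collapsed edges}

\begin{definition}
A pair $(\alpha,\beta)$ with $2\alpha \ne 0$ and $2\beta \ne 0$ is \emph{admissible} if either $\alpha = 3\beta$, or $p$ is prime and $\alpha \ne \pm\beta$.
\end{definition}

Fix an admissible pair, and let $z = (1,1) \in V_\alpha \oplus V_\beta$.

\begin{lemma}\label{l:lines}
The line $\R z$ belongs to a $G$-invariant set $\mathcal{C}$ of at least four lines in $V$, any four of which span $V$. Each line in $\mathcal{C}$ has stabilizer $\{ g : 2\beta g = 0\}$.
\end{lemma}
\begin{proof}
If $\alpha = 3\beta$, take the lines through $(e^{3i\vartheta},e^{i\vartheta})$ for $\vartheta \in \R/\pi\Z$. On these vectors, a nonzero linear form equals $e^{-3i\vartheta}$ times a nonzero polynomial of degree at most $3$ in $e^{2i\vartheta}$. So it vanishes on at most three of the lines. Otherwise, take the orbit of $\R z$. The weights $\pm\alpha,\pm\beta$ are distinct, and for $p$ prime, Chebotar\"ev's theorem says that every square submatrix of $(\zeta^{ij})_{i,j \in G}$ is invertible \cite{Tao05}.
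\end{proof}

Fix a vertex $v_0$ of the universal cover of $\T$, and assign the vector $g \cdot z$ to the vertex $g \cdot v_0$. The \emph{type} of a cell is the partition that records which of its corners lie on the same line. Thus a tetrahedron has type $1111$, $211$, $22$, $31$ or $4$. A cell of positive dimension is \emph{collapsed} if all of its corners lie on one line. In particular, an edge $e$ is collapsed exactly when $2\beta[e] = 0$. The vectors form a frame if and only if no edge is collapsed.

We need two more quantities. Let $\nu$ be the number of collapsed edges of degree three whose partner is not collapsed. Note that $\nu = 0$ when $p$ is odd. Let $\phi(k) \le 3$ be the dimension of the space of $\theta \in V^* \otimes_\R \C$ such that $\theta(z) = 0$ and
\begin{equation}\label{e:flex}
\theta(g \cdot z) + \zeta^{-kg}\,\theta((-g) \cdot z) = 0
\end{equation}
for every class $g$ of an edge that is not collapsed. In the language of rigidity theory \cite{Kal87}, these are infinitesimal flexes.

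\begin{proposition}\label{p:inequality}
Let $(\alpha,\beta)$ be admissible. Then, for all $k,k' \in G$,
\[
F_{s,t}(k) - F_{s,t}(k') \le 2N - 4 + \nu + 2\phi(k) - \lambda(k) + 2\phi(k') - \lambda(k').
\]
\end{proposition}
\begin{proof}
We first construct a framed subdivision $\T'$ of $\T$. Each tetrahedron is the join of the faces spanned by the blocks of its type. Replace it by the join of the barycentric subdivisions of these faces. This is compatible with the gluings, and the new vertices are the barycentres of the collapsed cells. Let $\Delta$ be the universal cover of $\T'$. Keep the vectors at the old vertices, and choose generic vectors at the new ones, equivariantly.

The old vertices of a tetrahedron of $\Delta$ lie on distinct lines of $\mathcal{C}$, so their vectors are independent. If its new vertices lie in different orbits, then its determinant is nonzero by genericity. The only other possibility arises in type $22$, when the new vertices are $y$ and $g \cdot y$, and the old vertices lie on lines $l \ne g \cdot l$. Choosing $z_y$ on a line of $\mathcal{C}$ other than $l$, $g \cdot l$ and $(-g) \cdot l$ gives four distinct lines of $\mathcal{C}$. So this determinant is also generically nonzero, and $\T'$ is framed.

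Next we construct an isotropic subspace. Let $E \subset \R[\Delta]_2$ be the span of the $x_e$, and write its elements as $f = \sum_e f_ex_e$. Suppose that a new vertex $y$ is joined, within some cell of the old triangulation, to corners $v$ and $w$ with $z_v = \pm z_w$. Say that $f$ is \emph{balanced} at $(y;v,w)$ if $f_{yv} = \pm f_{yw}$, with the same sign. Let $I \subset E$ be defined by the following conditions.
\begin{enumerate}
\item The coefficient of every old edge that is not collapsed is zero.
\item If $y$ is the barycentre of a collapsed cell of dimension $j$, then $f$ is balanced at $(y;v,w)$ for all corners $v,w$ of that cell. This amounts to $j$ equations.
\item In each tetrahedron of type $22$, choose one of the two collapsed edges, equivariantly. If $y$ is its midpoint and $v,w$ are the ends of the other, then $f$ is balanced at $(y;v,w)$.
\end{enumerate}
We claim that $\int_\Delta ff' = 0$ for $f,f' \in I$. A tetrahedron of type $1111$ contributes zero to \eqref{e:integral}, by (1). In any other old tetrahedron, choose a block with at least two corners, taking $\{v,w\}$ in type $22$. Each small tetrahedron inside it determines a full flag of faces of this block. Pair it with the small tetrahedron obtained by changing the vertex of this flag to the other end of its edge. The two share a triangle, and their remaining vertices lie on the same line. By (1)--(3), an element of $I$ restricts to the same polynomial on $V$ in both. The denominators in \eqref{e:integral} are opposite, because of the orientations. So the two terms cancel, proving the claim.

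We now estimate the dimension of the image $\bar I$ of $I$ in $A_2$. Let $v_*$, $e_*$ and $c_*$ be the numbers of orbits of new vertices, new edges, and equations in (2) and (3). Then $I$ is the kernel of an equivariant map $\R[G]^{e_*} \to \R[G]^{c_*}$, so $\dim I^k \ge e_* - c_*$. The relations defining $A_2$ are spanned by the elements $x_v\theta$ with $\theta \in V^*$, and the coefficient of $x_v^2$ in $x_v\theta$ is $\theta(z_v)$. Hence there is an exact sequence
\[
\bigoplus_v z_v^\perp \xrightarrow{\ \partial\ } E \longrightarrow A_2 \longrightarrow 0, \qquad \partial((\theta_v)_v) = \sum_v x_v\theta_v.
\]
By Lemma~\ref{l:dimension}, $(\ker\partial)^k$ has dimension $\lambda(k)$. A tuple of weight $k$ satisfies $\theta_{g \cdot v_0} = \zeta^{-kg}\, g \cdot \theta$, where $\theta = \theta_{v_0}$. In its image, the coefficient of an old edge from $v_0$ to $g \cdot v_0$ is the left hand side of \eqref{e:flex}. By (1), the preimage of $I^k$ in weight $k$ therefore has dimension at most $3v_* + \phi(k)$. Consequently,
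\[
\dim \bar I^k \ge e_* - c_* - 3v_* - \phi(k) + \lambda(k).
\]

Write $n_2,n_{21},n_3,\ldots$ for the number of cells of $\T$ of each type, so that $n_2$ counts collapsed edges. By Lemma~\ref{l:dimension}, $\dim A_2^k = N - 2 - n_2 + e_* - 3v_* + \lambda(k)$. The form on $A_2^k$ is nondegenerate and $\bar I^k$ is isotropic, so
\begin{equation}\label{e:sigmabound}
|\sigma(k)| \le \dim A_2^k - 2\dim\bar I^k \le N - 2 + 2\phi(k) - \lambda(k) + D,
\end{equation}
where $D := 3v_* - e_* + 2c_* - n_2$. The interior of a cell contributes to these counts as follows, and types that are not listed contribute nothing.
\[
\begin{array}{c|cccccc}
\textrm{type} & 2 & 21 & 3 & 22 & 31 & 4 \\ \hline
v_* & 1 & 0 & 1 & 0 & 0 & 1 \\
e_* & 2 & 1 & 6 & 1 & 1 & 14 \\
c_* & 1 & 0 & 2 & 1 & 0 & 3 \\ \hline
3v_* - e_* + 2c_* & 3 & -1 & 1 & 1 & -1 & -5
\end{array}
\]
Counting faces of tetrahedra gives $2n_{21} = 2n_{211} + 4n_{22} + 3n_{31}$ and $2n_3 = n_{31} + 4n_4$. Therefore
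\[
D = 2n_2 - n_{211} - n_{22} - 2n_{31} - 3n_4.
\]
The degrees of the collapsed edges sum to $n_{211} + 2n_{22} + 3n_{31} + 6n_4$, and hence
\[
2D \le \sum_{e \textrm{ collapsed}} (4 - \deg e).
\]
By Theorem~\ref{t:JR}, the positive terms of this sum come from edges of degree three and equal $1$. By Lemma~\ref{l:three}, a collapsed edge that is the partner of $j \ge 1$ edges contributes at most $4 - 5j \le -j$. So $2D \le \nu$. The result follows from \eqref{e:sigmabound} and Theorem~\ref{t:signature}.
\end{proof}

\begin{lemma}\label{l:rigid}
Let $p$ be odd and let $(\alpha,\beta)$ be admissible.
\begin{enumerate}
\item\label{i:cubic} If $\alpha = 3\beta$ and $\beta$ is a unit, then $\phi(0) = 2$ and $\phi(2\beta) = 1$.
\item\label{i:prime} If $p > 27$ is prime, then $\phi(k) = \lambda(k)$ for all $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases the weights $\gamma \in \{\pm\alpha,\pm\beta\}$ are distinct, and an edge is collapsed exactly when its class is zero. Writing $\theta(g \cdot z) = \sum_\gamma c_\gamma\zeta^{\gamma g}$ identifies $V^* \otimes_\R \C$ with $\C^4$. The conditions defining $\phi(k)$ say that the function
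\[
\psi(g) := \sum_\gamma c_\gamma \cos\left( 2\pi(\gamma + k/2)g/p \right)
\]
vanishes at $0$ and at the class of every edge.

For \eqref{i:cubic}, put $\vartheta = 2\pi\beta g/p$. If $k = 0$, then $\psi$ is a combination of $\cos\vartheta$ and $\cos3\vartheta$. These agree only at $g = 0$, so both coefficients vanish and $\phi(0) = 2$. If $k = 2\beta$, then $\psi$ is a combination of $1$, $\cos2\vartheta$ and $\cos4\vartheta$, and hence is a polynomial of degree at most $2$ in $\cos2\vartheta$. By Lemma~\ref{l:classes} this polynomial has at least three roots. So all three coefficients vanish and $\phi(2\beta) = 1$.

For \eqref{i:prime}, Lemma~\ref{l:classes} gives at least nine zeros of $\psi$. As $\psi$ is a combination of at most eight characters, Chebotar\"ev's theorem forces $\psi = 0$. So $\phi(k)$ is the number of pairs of distinct weights $\gamma,\gamma'$ that give the same cosine, that is, with $\gamma + \gamma' = -k$. This number is $\lambda(k)$.
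\end{proof}

\subsection{The lens spaces $L(p,1)$}

\begin{proof}[Proof of Theorem~\ref{t:Lp1}]
By \cite{JRT09}, we may assume that $p$ is odd. Let $t = (p-1)/2$, $\beta = t/2$ and $\alpha = 3\beta$. Then $s = 2t = -1$ in $G$, the element $\beta$ is a unit, and $(\alpha,\beta)$ is admissible. Since $q = 1$, equation \eqref{e:difference} gives
\[
\rho(k) - \rho(0) = \frac{2k(p-k)}{p} - 1 \quad \textrm{for } 0 < k < p.
\]
Using $\rho(t+1) = \rho(t)$, we compute
\begin{align*}
F_{s,t}(t) - F_{s,t}(0) &= \rho(t-1) + 3\rho(t) - 3\rho(1) - \rho(0) \\
&= \frac{p^2-9}{2p} + \frac{3(p^2-1)}{2p} - 4 - 3\left(1 - \frac2p\right) = 2p-7.
\end{align*}
By Lemma~\ref{l:rigid}, $\phi(0) = \lambda(0) = 2$ and $\phi(t) = \lambda(t) = 1$. Also $\nu = 0$. Proposition~\ref{p:inequality} gives $2p - 7 \le 2N - 1$, that is, $N \ge p-3$. The layered triangulation attains this bound.
\end{proof}

\section{Dedekind--Rademacher sums and continued fractions}\label{s:fractions}

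In this section, we find parameters for which $F_{s,t}(k) - F_{s,t}(k')$ is close to $2S$. The estimates are proved in Section~\ref{ss:quadratic} and Section~\ref{ss:patterns}, and are applied in Section~\ref{ss:applications}. When $\ell = 1$, Theorem~\ref{t:prime} and Theorem~\ref{t:general} follow from Theorem~\ref{t:Lp1}, so we assume that $\ell \ge 2$.

\subsection{A quadratic form}\label{ss:quadratic}

Let $q_0 = p$, $q_1 = q$ and $q_{j-1} = a_jq_j + q_{j+1}$, so that $q_\ell = 1$ and $q_{\ell+1} = 0$. For $y \in \R^\ell$, set $y_0 = y_{\ell+1} = 0$ and define
\[
(Jy)_j := a_jy_j + y_{j+1} - y_{j-1}, \qquad Q(y) := \sum_{j=1}^\ell (-1)^j(a_jy_j^2 + 2y_jy_{j+1}).
\]
Then $\partial Q/\partial y_j = 2(-1)^j(Jy)_j$. If $h$ is supported on indices of a single parity, then
\begin{equation}\label{e:shift}
Q(y+h) = Q(y) + \sum_j (-1)^j\left( a_jh_j^2 + 2h_j(Jy)_j \right).
\end{equation}
Let $\od$ and $\ev$ be the indicator vectors of the odd and even indices, let $\one = \od + \ev$, and let $\mathbf{e}_1 = (1,0,\ldots,0)$. The vector $\omega := (q_1,\ldots,q_\ell)/p$ satisfies $J\omega = \mathbf{e}_1$ and has order $p$ modulo $\Z^\ell$. Since $\det J = p$, there is a homomorphism
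\[
\pi : J^{-1}\Z^\ell \to G
\]
with kernel $\Z^\ell$ and $\pi(\omega) = 1$. For $k \in G$, let $Y_k := k\omega + (\h + \Z)^\ell$.

The following lemma is a version of the classical evaluation of Dedekind--Rademacher sums by the Euclidean algorithm (see \cite{Knu77}). We include a direct proof.

\begin{lemma}\label{l:quadratic}
There is a constant $C$ such that $2Q(y) = \rho(k) + C$ whenever $k \ne 0$ and $y \in Y_k \cap [-\h,\h]^\ell$. Moreover, $2Q(\h\one) = \rho(0) + C - 1$.
\end{lemma}
\begin{proof}
For real $0 < \xi < p$, let $y_j(\xi) = \xi\omega_j - \lfloor \xi\omega_j \rfloor - \h$. The coordinate $y_\ell$ has no jumps. Two consecutive coordinates never jump together, since $\gcd(q_j,q_{j+1}) = 1$. Between jumps, the derivative of $Q(y(\xi))$ is $-2y_1(\xi)$.

If $y_j$ jumps and $1 < j < \ell$, then $\xi\omega_{j-1} - \xi\omega_{j+1} = a_j\xi\omega_j$ is an integer. So $y_{j-1} = y_{j+1}$, and $Q$ takes the same value for $y_j = \h$ and $y_j = -\h$. The coordinate $y_1$ does not jump at an integer, and jumps at most once between $k$ and $k+1$. If it jumps at $k + x$, then $y_2 = x - \h$ there, so $Q$ increases by $2x-1$. In that case $2\int_k^{k+1} y_1 = y_1(k) + y_1(k+1) + 2x - 1$. With or without a jump,
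\[
Q(y(k+1)) - Q(y(k)) = -y_1(k) - y_1(k+1) \quad \textrm{for } 0 \le k \le p-2,
\]
where $y(0) = -\h\one$ is the limit from the right. Compare this with \eqref{e:difference}, noting that $y_1(k) = \saw{qk/p}$ for $k \ne 0$.
\end{proof}

\begin{lemma}\label{l:saddle}
Let $\epsilon \in \R^\ell$ and $r = J\epsilon$.
\begin{enumerate}
\item\label{i:lower} Suppose that $\epsilon + \h\od$ lies in $J^{-1}\Z^\ell$ and has image $k$, and that $|r_j| \le a_j$ for all even $j$. Then
\[
\rho(k) + C + \delta_k \ge 2Q(\epsilon) + \sum_{j \textrm{ even}} \left( \h a_j - 2|r_j| \right).
\]
\item\label{i:upper} Suppose that $\epsilon + \h\ev$ lies in $J^{-1}\Z^\ell$ and has image $k$, and that $|r_j| \le a_j$ for all odd $j$. Then
\[
\rho(k) + C - \delta_k \le 2Q(\epsilon) - \sum_{j \textrm{ odd}} \left( \h a_j - 2|r_j| \right).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $y \in Y_k$ is \emph{reduced at $j$} if $|(Jy)_j| \le \h a_j$. Then $a_jn^2 + 2n(Jy)_j \ge 0$ for all integers $n$.

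Let $k \ne 0$ and $y \in Y_k \cap [-\h,\h]^\ell$. Let $d_j \in \{1,2\}$ be the number of neighbours of $j$ in $\{1,\ldots,\ell\}$. Then $(Jy)_j$ is congruent to $\h(a_j + d_j)$ modulo $\Z$. Its absolute value is less than $\h(a_j + d_j)$, since two consecutive coordinates of $y$ cannot both be $\pm\h$. So $y$ is reduced at every index. For $k = 0$, the vector $\h\one$ is reduced at every even index, and $\h\one - \mathbf{e}_1$ is reduced at every odd index. By \eqref{e:shift}, $Q(\h\one - \mathbf{e}_1) = Q(\h\one) + 1$.

We prove \eqref{i:lower}. By the previous paragraph and Lemma~\ref{l:quadratic}, some $y \in Y_k$ is reduced at every odd index and has $2Q(y) = \rho(k) + C + \delta_k$. The entries of $h = y - \epsilon$ lie in $\Z$ at odd indices and in $\h + \Z$ at even indices. Let $y'$ agree with $\epsilon$ at odd indices and with $y$ at even indices. Two applications of \eqref{e:shift} give
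\[
2Q(y) \ge 2Q(y') = 2Q(\epsilon) + \sum_{j \textrm{ even}} (2a_jh_j^2 + 4h_jr_j).
\]
Each summand exceeds $\h a_j - 2|r_j|$ by at least $(2|h_j| - 1)(a_j(|h_j| + \h) - 2|r_j|)$. This is zero if $|h_j| = \h$, and is nonnegative if $|h_j| \ge \frac32$. The proof of \eqref{i:upper} is the same, with the parities exchanged and $Q$ replaced by $-Q$.
\end{proof}

\subsection{Choosing the parameters}\label{ss:patterns}

We will apply Lemma~\ref{l:saddle} at the corners of two parallelograms that are translates of each other, so that the terms $Q(\epsilon)$ cancel. Let $\eta_j = \h$ for $j \in \{1,\ell\}$, and $\eta_j = 0$ otherwise.

\begin{definition}
A \emph{pattern} is a choice, for each $1 \le j \le \ell$, of a quadruple $(u_j,w_j,b_j,b_j')$ of nonnegative elements of $\h\Z$ such that $u_j + b_j \le a_j$, $w_j + b_j' \le a_j$, and
\[
u_j + b_j \equiv w_j + b_j' \equiv \eta_j, \qquad u_j + w_j \equiv \eta_j + \h a_j \pmod{\Z}.
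\]
Its \emph{cost} is $L := \sum_j \left( 2\max(u_j,b_j) + 2\max(w_j,b_j') \right)$.
\end{definition}

Given a pattern, define $m,m' \in \R^\ell$ by $(m_j,m_j') = (b_j,b_j')$ for even $j$, and $(m_j,m_j') = (b_j',b_j)$ for odd $j$. Modulo $\Z$, the $j$th entry of $\h J\od$ is $\h a_j$ for odd $j$ and $\eta_j$ for even $j$. The same holds for $\h J\ev$ with the parities exchanged. Hence
\begin{equation}\label{e:cosets}
m \pm u,\ m' \pm w \in \h J\od + \Z^\ell, \qquad m \pm w,\ m' \pm u \in \h J\ev + \Z^\ell.
\end{equation}
Assume that $p$ is odd or that $u = 2w$, and set
\begin{align*}
k &:= \pi(J^{-1}m + \h\od), & s &:= \pi(J^{-1}u), \\
k' &:= \pi(J^{-1}m' + \h\ev), & t &:= \pi(J^{-1}w + \h\one).
\end{align*}
If $u = 2w$, then $u$ is integral, all four arguments lie in $J^{-1}\Z^\ell$ by \eqref{e:cosets}, and $s = 2t$. If $p$ is odd, we extend $\pi$ to $\h J^{-1}\Z^\ell$ by $\pi(y) := \pi(2y)/2$. The extension has kernel $\h\Z^\ell$.

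\begin{proposition}\label{p:oscillation}
Consider a pattern of cost $L$, and assume that $p$ is odd or that $u = 2w$. Let $Z$ be the number of zeros among the eight elements $k \pm s$, $k \pm t$, $k' \pm s$, $k' \pm t$ of $G$. Then
\[
F_{s,t}(k) - F_{s,t}(k') + Z \ge 2S - 2L.
\]
\end{proposition}
\begin{proof}
By \eqref{e:cosets}, Lemma~\ref{l:saddle}\eqref{i:lower} applies with $r = m \pm u$ and $r = m' \pm w$. It gives lower bounds for $\rho(k \pm s)$ and $\rho(k' \pm t)$. Likewise, Lemma~\ref{l:saddle}\eqref{i:upper} applies with $r = m \pm w$ and $r = m' \pm u$, and gives upper bounds for $\rho(k \pm t)$ and $\rho(k' \pm s)$. Subtract the last four inequalities from the first four. The constants $C$ cancel, and the values of $Q$ cancel by the parallelogram law. Each index $j$ contributes
\[
2a_j - 2\left( |b_j + u_j| + |b_j - u_j| + |b_j' + w_j| + |b_j' - w_j| \right),
\]
and these terms sum to $2S - 2L$.
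\end{proof}

\subsection{Applications to complexity}\label{ss:applications}

Call the indices $1$ and $\ell$ \emph{ends}, and the others \emph{interior}. We will use the following quadruples $(u_j,w_j,b_j,b_j')$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|cc|cc}
 & \textrm{Theorem~\ref{t:general}} & \textrm{cost} & \textrm{Theorem~\ref{t:prime}} & \textrm{cost} \\ \hline
\textrm{interior, } a_j \textrm{ even} & (0,0,0,0) & 0 & (0,0,0,0) & 0 \\
\textrm{interior, } a_j \textrm{ odd} & (1,\h,0,\h) & 3 & (\h,0,\h,0) \textrm{ or } (0,\h,0,\h) & 1 \\
\textrm{end, } a_j \textrm{ even} & (1,\h,\h,0) & 3 & (\h,0,0,\h) \textrm{ or } (0,\h,\h,0) & 2 \\
\textrm{end, } a_j \textrm{ odd} & (0,0,\h,\h) & 2 & (0,0,\h,\h) \textrm{ or } (\h,\h,0,0) & 2
\end{array}
\]

\begin{proof}[Proof of Theorem~\ref{t:general}]
The first column of quadruples gives a pattern with $u = 2w$ and $L \le 3o+6$. By Proposition~\ref{p:oscillation},
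\begin{equation}\label{e:cubicbound}
F_{2t,t}(k) - F_{2t,t}(k') + Z \ge 2S - 6o - 12.
\end{equation}

Suppose that $p$ is odd, and take $\beta = t/2$ and $\alpha = 3\beta$. If this pair is not admissible, then $2t = \pm t$ and $F_{2t,t} = 0$. Since $Z \le 8$, we get $S - 3o - 10 \le 0$, and there is nothing to prove. Otherwise, apply Proposition~\ref{p:inequality}. Here $\nu = 0$, $\phi \le 3$ and $Z \le \lambda(k) + \lambda(k')$, so the left hand side of \eqref{e:cubicbound} is at most $2N+8$. This proves \eqref{i:odd}, and hence \eqref{i:all} for odd $p$.

Suppose that $p$ is even, and represent $t$ by an integer. For $1 \le i \le n$, choose an integer $t_i \equiv 2^i \pmod{2^{i+1}}$ with $|t_i - t| \le 2^n$. By \eqref{e:difference}, consecutive values of $\rho$ differ by at most $2$. So $F_{2t_i,t_i}$ and $F_{2t,t}$ differ by at most $12 \cdot 2^n$ everywhere, and \eqref{e:cubicbound} gives
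\begin{equation}\label{e:perturbed}
F_{2t_i,t_i}(k) - F_{2t_i,t_i}(k') \ge 2S - 6o - 20 - 24 \cdot 2^n.
\end{equation}
If some pair $(3t_i/2,t_i/2)$ is not admissible, then the left hand side is zero and again there is nothing to prove. Otherwise, an edge with partner $e'$ is counted by $\nu$ for the $i$th pair exactly when $t_i[e'] \equiv p/2 \pmod p$. This congruence determines the power of $2$ dividing $t_i$, so it holds for at most one $i$. By Lemma~\ref{l:three}, some $i$ has $\nu \le N/(2n)$. For this $i$, Proposition~\ref{p:inequality} bounds the left hand side of \eqref{e:perturbed} by $2N + 8 + N/(2n)$. This proves \eqref{i:all}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:prime}]
We use the second column of quadruples, so that $L = o + 4$. Call an index \emph{single} if it belongs to one of the two middle rows. A single index exists, since otherwise $J\one \in 2\Z^\ell$ and $p = \det J$ would be even. At a single index, exactly one of $u_j,w_j$ is nonzero and exactly one of $m_j,m_j'$ is nonzero. Switching between the two options switches both. In particular, $u \ne \pm w$, and at least one of $m,m'$ is nonzero.

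We claim that the options can be chosen so that $u$ and $w$ are nonzero and, if $o \ge 1$, so that $m$ and $m'$ are both nonzero. There are three cases.
\begin{itemize}
\item If $a_1$ and $a_\ell$ are both odd, use $(0,0,\h,\h)$ at one end and $(\h,\h,0,0)$ at the other.
\item Suppose that exactly one of them is odd. If $o = 0$, use $(\h,\h,0,0)$ at that end. If $o \ge 1$, use $(0,0,\h,\h)$ there, and use two single indices to make $u$ and $w$ nonzero.
\item If both are even, use the ends to make $u$ and $w$ nonzero. If $o \ge 1$, use an interior single index to make both $m$ and $m'$ nonzero.
\end{itemize}

If $\epsilon \in \h\Z^\ell$ is nonzero, then $\langle \epsilon,J\epsilon \rangle = \sum_j a_j\epsilon_j^2 \ge 2\sum_j |\epsilon_j|$, since $a_j \ge 4$. So some entry of $J\epsilon$ has absolute value at least $2$. Therefore $\pi(J^{-1}r) \ne 0$ for every nonzero $r \in \h\Z^\ell$ with entries in $[-1,1]$. Taking $r = u$, $w$ and $u \pm w$ shows that $s$, $t$ and $s \pm t$ are nonzero. So $\alpha = (s+t)/2$ and $\beta = (s-t)/2$ form an admissible pair.

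The eight vectors in \eqref{e:cosets} are nonzero, because $J^{-1}\Z^\ell/\Z^\ell$ has no element of order two. Hence $Z = 0$. It follows that $\lambda(k)$ equals $2$ if $m = 0$ and equals $0$ otherwise, and similarly for $k'$ and $m'$. Thus $\lambda(k) + \lambda(k')$ is at most $2$, and is zero if $o \ge 1$.

Since $S \ge 13$ and $\ell \ge 2$, we have $p > a_1 \cdots a_\ell \ge 36$. So $\phi = \lambda$ by Lemma~\ref{l:rigid}. Proposition~\ref{p:inequality} and Proposition~\ref{p:oscillation} now give
\[
2S - 2o - 8 \le 2N - 4 + \lambda(k) + \lambda(k'),
\]
and hence $N \ge S - 2 - \max(o,1)$.
\end{proof}

\begin{example}
Let $p/q = 29/7 = [4,7]$. The proof gives $u = (\h,\h)$, $w = (0,\h)$, $m = (\h,0)$ and $m' = 0$, so that $(s,t,k,k') = (17,2,15,0)$. From \eqref{e:difference}, we find $F_{s,t}(15) = 198/29$ and $F_{s,t}(0) = -208/29$. The difference is $14 = 2S - 2L$, so Proposition~\ref{p:oscillation} is sharp here.
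\end{example}

\begin{proof}[Proof of Corollary~\ref{c:asymptotic}]
Write $c = c(L(p,q))$. The first assertion is clear when $\ell = 1$. In general $p \ge ((1+\sqrt5)/2)^\ell$, so \eqref{e:MP} gives $\ell \le 1.68(c+1)$. For $\ell \ge 2$, Theorem~\ref{t:general}\eqref{i:all} with $n = 1$ gives $S \le \frac54c + 3(\ell-2) + 38 \le 7c + 38$.

Let $q$ be chosen uniformly among the residues coprime to $p$. By \cite{ABH24}, the ratio $S(p,q)/(\log p\log\log p)$ converges in probability to $12/\pi^2$ as $p \to \infty$. Since $o \le \ell = O(\log p)$, the ratio $o/S$ converges in probability to zero. The second assertion follows from the upper bound $c \le S-3$ and Theorem~\ref{t:general}\eqref{i:all}, with $n$ fixed and large in terms of $\varepsilon$.
\end{proof}

When $p$ is odd, Theorem~\ref{t:general} determines $c(L(p,q))$ up to an error of $3o+7$. We end with a weak form of Conjecture~\ref{c:main} that our method leaves open.

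\begin{question}
Is $S(p,q) - c(L(p,q))$ bounded independently of $p$ and $q$?
\end{question}

\begin{thebibliography}{McM93}

\bibitem[ABH24]{ABH24}
C.~Aistleitner, B.~Borda, and M.~Hauke, \emph{On the distribution of partial quotients of reduced fractions with fixed denominator}, Trans. Amer. Math. Soc. \textbf{377} (2024), 1371--1408.

\bibitem[Adi95]{Adi95}
R.~M. Adin, \emph{On face numbers of rational simplicial polytopes with symmetry}, Adv. Math. \textbf{115} (1995), 269--285.

\bibitem[BP15]{BP15}
V.~M. Buchstaber and T.~E. Panov, \emph{Toric topology}, Mathematical Surveys and Monographs, vol. 204, Amer. Math. Soc., 2015.

\bibitem[Bri97]{Bri97}
M.~Brion, \emph{The structure of the polytope algebra}, Tohoku Math. J. (2) \textbf{49} (1997), 1--32.

\bibitem[Bur04]{Bur04}
B.~A. Burton, \emph{Face pairing graphs and 3-manifold enumeration}, J. Knot Theory Ramifications \textbf{13} (2004), 1057--1101.

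\bibitem[CG86]{CG86}
A.~J. Casson and C.~McA. Gordon, \emph{Cobordism of classical knots}, \`A la recherche de la topologie perdue, Progr. Math., vol.~62, Birkh\"auser, 1986, pp.~181--199.

\bibitem[Cha16]{Cha16}
J.~C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. \textbf{69} (2016), 1154--1209.

\bibitem[JR03]{JR03}
W.~Jaco and J.~H. Rubinstein, \emph{$0$-efficient triangulations of 3-manifolds}, J. Differential Geom. \textbf{65} (2003), 61--168.

\bibitem[JR06]{JR06}
W.~Jaco and J.~H. Rubinstein, \emph{Layered-triangulations of 3-manifolds}, arXiv:math/0603601, 2006.

\bibitem[JRT09]{JRT09}
W.~Jaco, J.~H. Rubinstein, and S.~Tillmann, \emph{Minimal triangulations for an infinite family of lens spaces}, J. Topol. \textbf{2} (2009), 157--180.

\bibitem[JRT11]{JRT11}
W.~Jaco, J.~H. Rubinstein, and S.~Tillmann, \emph{Coverings and minimal triangulations of 3-manifolds}, Algebr. Geom. Topol. \textbf{11} (2011), 1257--1265.

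\bibitem[Kal87]{Kal87}
G.~Kalai, \emph{Rigidity and the lower bound theorem. I}, Invent. Math. \textbf{88} (1987), 125--151.

\bibitem[KM02]{KM02}
I.~G. Korepanov and E.~V. Martyushev, \emph{Distinguishing three-dimensional lens spaces $L(7,1)$ and $L(7,2)$ by means of classical pentagon equation}, J. Nonlinear Math. Phys. \textbf{9} (2002), 86--98.

\bibitem[Knu77]{Knu77}
D.~E. Knuth, \emph{Notes on generalized Dedekind sums}, Acta Arith. \textbf{33} (1977), 297--325.

\bibitem[LP24]{LP24}
M.~Lackenby and J.~S. Purcell, \emph{The triangulation complexity of elliptic and sol 3-manifolds}, Math. Ann. \textbf{390} (2024).

\bibitem[Mat90]{Mat90}
S.~V. Matveev, \emph{Complexity theory of three-dimensional manifolds}, Acta Appl. Math. \textbf{19} (1990), 101--130.

\bibitem[McM93]{McM93}
P.~McMullen, \emph{On simple polytopes}, Invent. Math. \textbf{113} (1993), 419--444.

\bibitem[Moi52]{Moi52}
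E.~E. Moise, \emph{Affine structures in 3-manifolds. V. The triangulation theorem and Hauptvermutung}, Ann. of Math. (2) \textbf{56} (1952), 96--114.

\bibitem[MP01]{MP01}
B.~Martelli and C.~Petronio, \emph{Three-manifolds having complexity at most 9}, Experiment. Math. \textbf{10} (2001), 207--236.

\bibitem[MPe01]{MPe01}
S.~V. Matveev and E.~L. Pervova, \emph{Lower bounds for the complexity of three-dimensional manifolds}, Dokl. Akad. Nauk \textbf{378} (2001), 151--152.

\bibitem[Nak17]{Nak17}
K.~Nakamura, \emph{The complexity of prime 3-manifolds and the first $\mathbb{Z}/2\mathbb{Z}$-cohomology of small rank}, arXiv preprint, 2017.

\bibitem[Pac91]{Pac91}
U.~Pachner, \emph{P.L. homeomorphic manifolds are equivalent by elementary shellings}, European J. Combin. \textbf{12} (1991), 129--145.

\bibitem[Sta87]{Sta87}
R.~P. Stanley, \emph{On the number of faces of centrally-symmetric simplicial polytopes}, Graphs Combin. \textbf{3} (1987), 55--66.

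\bibitem[Sta91]{Sta91}
R.~P. Stanley, \emph{$f$-vectors and $h$-vectors of simplicial posets}, J. Pure Appl. Algebra \textbf{71} (1991), 319--331.

\bibitem[Stp23]{Stp23}
A.~Stapledon, \emph{Equivariant Ehrhart theory, commutative algebra and invariant triangulations of polytopes}, arXiv preprint, November 2023.

\bibitem[Tao05]{Tao05}
T.~Tao, \emph{An uncertainty principle for cyclic groups of prime order}, Math. Res. Lett. \textbf{12} (2005), 121--127.

\end{thebibliography}

\end{document}
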